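# The favourite region conjecture and divergence of free energy fluctuations for directed polymers in every dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the directed polymer on $\mathbb Z^d$ in an i.i.d. environment with some exponential moment. In every dimension and throughout the low temperature phase, we prove the favourite region conjecture: the position of the polymer is tight around its quenched mode, uniformly in the length and in the time of observation. We also prove that the polymer measure is asymptotically a single pure state, and that the fluctuations of the free energy diverge. No exact solvability or curvature assumption is used.

## 1. Introduction

Let $d\ge1$ and let $\omega(t,x)$, $t\ge1$, $x\in\mathbb Z^d$, be i.i.d. real random variables. The inverse temperature is absorbed into $\omega$. With $P$ the law of simple random walk $S$ started at $0$, put
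$$\rho_n(dS)=\frac1{Z_n}\exp\Big(\sum_{t=1}^n\omega(t,S_t)\Big)P(dS),\qquad \pi_{n,t}(x)=\rho_n(S_t=x),$$
where $Z_n$ is the normalizing constant. We write $\mathbb P,\mathbb E$ for the environment, and assume throughout:

**(H1)** $\mathbb E e^{c_0|\omega|}<\infty$ for some $c_0\in(0,1]$.

**(H2)** $p:=\lim_n n^{-1}\mathbb E\log Z_n$ is strictly smaller than $\lambda:=\log\mathbb Ee^{\omega}\in(-\infty,\infty]$.

Condition (H2) defines the low temperature phase. For nonconstant weights with all exponential moments, it always holds when $d=1,2$ [11, 21].

Both conditions hold for the log-gamma polymer without boundaries, $e^{-\omega}\sim\mathrm{Gamma}(\mu)$, for every $\mu>0$. Indeed, $p=-\Psi(\mu/2)-\log2$ by [25], where $\Psi$ is the digamma function. Also $\lambda=-\log(\mu-1)$ if $\mu>1$ and $\lambda=\infty$ otherwise, and $\Psi(x)>\log(x-\frac12)$.

### Previous results

The *favourite region conjecture* says that at low temperature the quenched law of the endpoint lives in one region of stochastically bounded diameter.

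- Carmona–Hu [7] and Comets–Shiga–Yoshida [10] showed that the endpoint law has macroscopic atoms.
- Comets and Nguyen [9] proved the conjecture for the stationary log-gamma polymer, leaving open the model without boundaries. Das and Zhu proved it for the continuum polymer [13], and proved endpoint localization for the bound phase of the half-space log-gamma polymer [14]. These models are one-dimensional and exactly solvable.
- For general weights and dimension, the strongest result is due to Bates and Chatterjee [4]. The endpoint law is asymptotically purely atomic in the Cesàro sense, and for each $\delta>0$ it puts mass $1-\delta$ on a set of bounded diameter along a set of lengths of *positive density*. Even density close to one was left open.
- Results on path localization [8, 5, 3] give positive overlap with a favourite path or, for Gaussian weights, with one of finitely many paths.

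The fluctuations of $\log Z_n$ are known to diverge when $d=1$ [23, 6], with the exact exponent in solvable cases [25]. I know of no previous proof of divergence for this model at fixed temperature in any dimension $d\ge2$.

### New results

We write $|\cdot|$ for the sup norm on $\mathbb Z^d$.

**Theorem 1 (favourite region).** *Let $\ell_{n,t}$ be any mode of $\pi_{n,t}$. Then*
$$\lim_{K\to\infty}\ \sup_{n\ge1}\ \max_{0\le t\le n}\ \mathbb E\,\rho_n\big(|S_t-\ell_{n,t}|>K\big)=0 .$$

The case $t=n$ is the conjecture. We deduce it from a stronger statement. Let $\mathcal D_n(s,t)\in[0,1]$ be the total variation distance between the law of $(S_s,S_t)$ under $\rho_n$ and $\pi_{n,s}\otimes\pi_{n,t}$.

**Theorem 2 (one pure state).**
$$\lim_{r\to\infty}\ \sup\big\{\mathbb E\,\mathcal D_n(s,t):\ 0\le s\le t\le n,\ t-s\ge r\big\}=0 .$$

**Theorem 3 (divergence of fluctuations).** *For every $B>0$,*
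$$\lim_{n\to\infty}\ \sup_{y\in\mathbb R}\ \mathbb P(|\log Z_n-y|\le B)=0 .$$
*In particular, $\operatorname{Var}\log Z_n\to\infty$.*

**Corollary 4.** *(a) There are nearest-neighbour paths $\Gamma^n$, depending only on the environment, such that*
$$\lim_{K\to\infty}\sup_n\frac1n\sum_{t=1}^n\mathbb E\,\rho_n(|S_t-\Gamma^n_t|>K)=0.$$
*(b) Let $O_n=\frac1n\sum_{t=1}^n1\{S_t=S'_t\}$ be the overlap of two independent samples from $\rho_n$. Then*
$$\mathbb E\operatorname{Var}_{\rho_n^{\otimes2}}(O_n)\to0,\qquad\lim_{\delta\downarrow0}\limsup_n\mathbb E\,\rho_n^{\otimes2}(O_n<\delta)=0 .$$

Thus there is no replica symmetry breaking in any finite dimension, in agreement with the picture of Fisher and Huse [17]. Trees behave in the opposite way: at low temperature, the free energy is tight after centering and the mass splits into Poisson–Dirichlet pieces [16, 2].

Condition (H2) is sharp. If $p=\lambda$ and all exponential moments are finite, weak disorder holds [20]. Then $\log Z_n-n\lambda$ converges and the endpoint is diffusive [12].

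We do not obtain rates, or convergence in law of the recentered endpoint distribution.

### Outline and sources of ideas

Section 3 shows that the upper large deviation rate function of the free energy has slope zero at $p$. This is false on trees. Consequently, if exponentially many sites competed for the polymer, inserting extra time layers would increase the free energy too quickly. Sections 4–6 turn this into a bound on the number of competitors, valid for all large lengths. Section 7 shows that the presence of several pure states would force exponentially many competitors.

Fractional moments are used as in [11], and Lemma 2.2 is in the spirit of Alexander [1]. Rare peaks of logarithmic duration were used by Junk and Lacoin [19] to compare strong and very strong disorder. Section 5 is a random energy model computation. Section 7 is inspired by the work of Ruzmaikina–Aizenman [24] and Ghirlanda–Guerra [18]. Besides textbook facts, the proofs use only Deny's theorem, which is stated in Section 7.

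## 2. Preliminaries

Subtracting a constant from $\omega$, **we assume $p=0$**, so that $\lambda>0$. Let $\mathcal F_t$ be generated by the weights up to time $t$. Put
$$Z_{s,t}(x,y)=E\Big[e^{\sum_{r=s+1}^t\omega(r,\,x+S_{r-s})};\ x+S_{t-s}=y\Big],\qquad z_n=Z_{0,n}(0,\cdot),$$
where $E$ is expectation under $P$. Write $\|z\|_\gamma=(\sum_xz(x)^\gamma)^{1/\gamma}$, so that $Z_n=\|z_n\|_1$.

For $0<\gamma\le1$, the sequence $\mathbb E\|z_n\|_\infty^\gamma$ is supermultiplicative, by restarting from a maximizing site. The sequence $M_n(\gamma)=\mathbb E\|z_n\|_\gamma^\gamma$ is submultiplicative, since $u\mapsto u^\gamma$ is subadditive. They differ by at most a polynomial factor, so they have a common exponential rate $\Lambda(\gamma)$, and
$$\mathbb E\|z_n\|_\infty^\gamma\le e^{n\Lambda(\gamma)}\le M_n(\gamma)\le(2n+1)^d\,\mathbb E\|z_n\|_\infty^\gamma. \tag{2.1}$$
Set $\Lambda(0)=0$. The function $\Lambda$ is convex, finite on $[0,c_0]$, and nonnegative by Jensen's inequality. Also $\Lambda(1)=\lambda$.

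If each $\xi_x$ is a function of $Z_{s,s+k}(x,\cdot)$, then variables at sites with mutual distances greater than $2k$ are independent. Hence
$$\operatorname{Var}\sum_x\xi_x\le(4k+1)^d\sum_x\mathbb E\xi_x^2. \tag{2.2}$$

**Lemma 2.1.** *If $\Lambda(\gamma)<\infty$ and $\tau\ge1$ is a bounded stopping time, then*
$$\mathbb E\big[e^{-\tau\Lambda(\gamma)}\|z_\tau\|_\infty^\gamma\big]\le1\le\mathbb E\big[e^{-\tau\Lambda(\gamma)}\|z_\tau\|_\gamma^\gamma\big].$$

*Proof.* Let $a_n=e^{-n\Lambda(\gamma)}\mathbb E\|z_n\|_\infty^\gamma$ and $b_j=e^{-j\Lambda(\gamma)}\mathbb E[\|z_j\|_\infty^\gamma;\tau=j]$. Restarting at $\tau$ gives $a_n\ge\sum_jb_ja_{n-j}$ for large $n$. If $\sum b_j>1$, then $a_n\to\infty$, contrary to (2.1).

With $\|\cdot\|_\gamma$ in place of $\|\cdot\|_\infty$, the recursive inequality is reversed. Then $\sum b_j<1$ would give $a_n\to0$, again contrary to (2.1). ∎

**Lemma 2.2.** *(i) $\Lambda(\gamma)\le C\gamma^{5/3}$ on $[0,c_0]$.*

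*(ii) Let $X_n$ be $\log\|z_n\|_\gamma$ for a fixed $\gamma\in(0,\infty]$, or $\log z_n(0)$ with $n$ even. Then $\mathbb E|X_n|\le Cn^{2/3}$ and $\mathbb P(|X_n|>n^{3/4})\le C/n$.*

*Proof.* Let $X$ be $\log\|z_n\|_\gamma$, or $\log z_n(x)$ for a reachable $x$. Its $t$-th martingale difference is bounded in absolute value by $V_t+\mathbb EV_t$, where $V_t=\max_{|x|\le n}|\omega(t,x)|$. By (H1) and Jensen's inequality, $\mathbb Ee^{cV_t/\log n}\le2$. So each difference has conditional moment generating function at most $\exp(Cu^2\log^2n)$ for $|u|\le c'/\log n$. For large $n$ this gives
$$\mathbb E\exp\big(\pm n^{-1/2}(X-\mathbb EX)\big)\le e^{C\log^2n}. \tag{2.3}$$
Together with (2.1), we obtain
$$0\le n\Lambda(n^{-1/2})\le n^{-1/2}\max_x\mathbb E\log z_n(x)+C\log^2n .$$
The sequence $\mathbb E\log Z_n$ is superadditive, so it is at most $np=0$. Thus $\Lambda(n^{-1/2})\le Cn^{-1}\log^2n$. Part (i) follows because $\Lambda$ is nondecreasing.

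We also get $\max_x\mathbb E\log z_n(x)\ge-C\sqrt n\log^2n$. By going to $x$ and back, $\mathbb E\log z_{2n}(0)\ge2\,\mathbb E\log z_n(x)$. Hence $|\mathbb EX_n|\le C\sqrt n\log^2n$, and (2.3) gives (ii). ∎

**Lemma 2.3.** *If $0<\gamma\le1$ and $\Lambda(\gamma)\in(0,\infty]$, there is $s>0$ such that, for all large even $m$,*
$$\mathbb P(z_m(0)\ge e^{sm})\ge e^{-\gamma sm}.$$

*Proof.* By (2.1), $\mathbb Ez_h(x)^\gamma>1$ for some $h$ and $x$. Going to $x$ and back gives $\mathbb Ez_{2h}(0)^\gamma>1$. Let $\xi=\min(\log z_{2h}(0),A)$, with $A$ so large that $K=\log\mathbb Ee^{\gamma\xi}>0$. Under the law tilted by $e^{\gamma\xi-K}$, the mean $a$ of $\xi$ is at least $K/\gamma$, by convexity.

Let $\varepsilon=K/4$. By a change of measure and the law of large numbers, independent copies of $\xi$ satisfy
$$\mathbb P\big(\xi_1+\dots+\xi_j\ge j(a-\varepsilon)\big)\ge\tfrac12e^{jK-j\gamma(a+\varepsilon)}$$
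for large $j$. Concatenate $j=\lfloor m/2h\rfloor$ blocks and a remainder of bounded length. Since $K>3\gamma\varepsilon$, the claim holds with $s=(a-2\varepsilon)/2h$. ∎

## 3. High peaks are cheap

**Proposition 3.1.** *$\Lambda(\gamma)>0$ for every $\gamma\in(0,1]$.*

*Proof.* Suppose that $\alpha=\sup\{\gamma\in[0,1]:\Lambda(\gamma)=0\}$ is positive. Fatou's lemma gives $\mathbb E\|z_n\|_\infty^\alpha\le1$. So $\Lambda(\alpha)=0$ and $\alpha<1$.

Choose $\gamma\in(0,\alpha)$ with $(d+1)(\alpha-\gamma)/\gamma\le1/4$, and put $A=(d+1)/(\alpha-\gamma)$. Let $N$ be large and $k\le N$. By (2.1), $\sum_x\mathbb Ez_k(x)^\gamma\ge1$. Values below $N^{-(d+1)/\gamma}$ contribute $O(1/N)$ to this sum. So do values above $N^A$, for which $z^\gamma\le N^{-d-1}z^\alpha$. Therefore
$$\sum_x\mathbb E\big[z_k(x)^\alpha;\ z_k(x)\le N^A\big]\ge\tfrac12N^{-1/4}. \tag{3.1}$$

Put $B=\alpha A+2d+2$, and choose $\alpha'\in(\alpha,1]$ with $B(\alpha'-\alpha)/\alpha\le1/4$. Take $s$ from Lemma 2.3 applied to $\alpha'$. Let $m=O(\log N)$ be the least even integer with $e^{\alpha sm}\ge N^B$. By Markov's inequality and Lemma 2.3, the probability $q=\mathbb P(z_m(0)\ge e^{sm})$ satisfies
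$$q\le N^{-B},\qquad qe^{\alpha sm}\ge cN^{-1/4}.$$

For $k\in\{m,2m,\dots\}$ with $k\le N$, and $|x|\le N$, call $(k,x)$ a *peak* if $Z_{k,k+m}(x,x)\ge e^{sm}$. Let $E_k\in\mathcal F_k$ be the event that no peak has time coordinate less than $k$. Since $\mathbb P(E_k^c)\le(2N+1)^dN^{1-B}$, (3.1) gives
$$\mathbb E[\|z_k\|_\alpha^\alpha;E_k]\ge\tfrac14N^{-1/4}.$$

Condition on $\mathcal F_k$. Some coset of $(2m+1)\mathbb Z^d$ carries at least a fraction $(2m+1)^{-d}$ of $\|z_k\|_\alpha^\alpha$. The peak events at time $k$ in this coset are independent. Each is the only one of them to occur with probability at least $q/2$.

Let $\tau$ be $m$ plus the time of the first peak, or $N+m+1$ if there is none. This is a bounded stopping time. By Lemma 2.1,
$$1\ge\mathbb E\|z_\tau\|_\infty^\alpha\ge\sum_k\frac{qe^{\alpha sm}}{2(2m+1)^d}\,\mathbb E[\|z_k\|_\alpha^\alpha;E_k]\ge\frac{cN^{1/2}}{(\log N)^{d+1}} .$$
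This is false for large $N$. ∎

## 4. Quantitative strict convexity

Since $\lambda>0$, we can fix $b>0$ with $\mathbb P(\omega\ge2b)>0$. Using Lemma 2.2(i), fix $\theta\in(0,c_0/2]$ with $\Lambda(2\theta)\le b\theta$. All slopes of $\Lambda$ on $[0,\theta]$ then lie in $[0,b]$. In this section $\alpha_0\in(0,\theta)$ is arbitrary, and constants may depend on it.

**Lemma 4.1.** *$\mathbb E\|z_n\|_{\gamma/2}^\gamma\le Ce^{n\Lambda(\gamma)}$ for all $n$ and all $\gamma\in[\alpha_0,\theta]$.*

*Proof.* We have $\Lambda(\gamma)>2\Lambda(\gamma/2)$. Otherwise $\Lambda$ would be linear on $[0,\gamma]$, hence zero there by Lemma 2.2(i), contrary to Proposition 3.1. By continuity and (2.1), we can fix $k$ such that $4M_k(\gamma/2)^2\le e^{k\Lambda(\gamma)}$ on $[\alpha_0,\theta]$.

Let $T_n=\sum_xz_n(x)^{\gamma/2}$. Then $T_{n+k}\le\sum_xz_n(x)^{\gamma/2}\sum_yZ_{n,n+k}(x,y)^{\gamma/2}$. By (2.2),
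$$\mathbb E[T_{n+k}^2\mid\mathcal F_n]\le M_k(\gamma/2)^2T_n^2+CT_n\|z_n\|_\infty^{\gamma/2}\le2M_k(\gamma/2)^2T_n^2+C\|z_n\|_\infty^\gamma .$$
So $u_n=e^{-n\Lambda(\gamma)}\mathbb ET_n^2$ satisfies $u_{n+k}\le u_n/2+C$, and is bounded. ∎

**Proposition 4.2.** *If $\alpha_0\le\alpha-\eta<\alpha+\eta\le\theta$, then*
$$\Delta:=\Lambda(\alpha+\eta)+\Lambda(\alpha-\eta)-2\Lambda(\alpha)\ge\exp(-C\eta^{-2d-2}).$$

*Proof.* Put
$$a=\frac{\Lambda(\alpha+\eta)-\Lambda(\alpha)}\eta\le b,\qquad I=a\alpha-\Lambda(\alpha)\ge0,\qquad y_k=e^{-ak}z_k .$$
For $k\le1/\Delta$ (all $k$ if $\Delta=0$), Lemma 4.1 gives
$$e^{kI}\,\mathbb E\|y_k\|_\alpha^{\alpha+\eta}\le C,\qquad e^{kI}\,\mathbb E\|y_k\|_{\alpha-\eta}^{\alpha-\eta}\le Ce^{k\Delta}\le C'.$$
Let $E_k=\{e^{-U}\le\|y_k\|_\infty\le\|y_k\|_\alpha\le e^U\}$. Since $\|y\|_\alpha^\alpha\le\|y\|_\infty^\eta\|y\|_{\alpha-\eta}^{\alpha-\eta}$, taking $U=C_1/\eta$ with $C_1$ large yields
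$$e^{kI}\,\mathbb E[\|y_k\|_\alpha^\alpha;E_k^c]\le Ce^{-\eta U}\le\tfrac14. \tag{4.1}$$

Define $\tau=\min\{j\ge1:\|y_j\|_\alpha^\alpha\le\frac14\|y_j\|_\infty^{\alpha+\eta}\}$, and note that $\|y_\tau\|_\infty\ge1$ when $\tau<\infty$. Apply Lemma 2.1 to $\tau\wedge k$. Its first inequality, with exponent $\alpha+\eta$, gives
$$\mathbb E[e^{\tau I};\tau\le k]\le\mathbb E[e^{\tau I}\|y_\tau\|_\infty^{\alpha+\eta};\tau\le k]\le1\qquad\text{for all }k. \tag{4.2}$$
Its second inequality, with exponent $\alpha$, then gives $e^{kI}\mathbb E[\|y_k\|_\alpha^\alpha;\tau>k]\ge3/4$. With (4.1), we get
$$e^{kI}\,\mathbb P(\tau>k,\ E_k)\ge\tfrac12e^{-U}\qquad(1\le k\le1/\Delta). \tag{4.3}$$

Condition on $\mathcal F_k$ and suppose that $E_k$ holds. Let $x^*$ maximize $y_k$, and let $m=\lceil C_2\eta^{-2}\rceil$. Consider two events:

1. $\omega(j,x)\ge2b$ whenever $k<j\le k+m$ and $|x-x^*|\le m$.
2. $\sum_{|x-x^*|>2m}y_{k+m}(x)^\alpha\le2(2m+1)^de^U$.

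They depend on disjoint sets of weights. The sum in the second has conditional mean at most $e^{-a\alpha m}M_m(\alpha)e^U\le(2m+1)^de^U$. So both occur with probability at least $q:=\frac12e^{-Cm^{d+1}}$.

When both occur and $C_2$ is large,
$$\|y_{k+m}\|_\infty\ge\frac{e^{bm-U}}{(2m+1)^d}\ge\big(12(4m+1)^de^U\big)^{1/\eta}.$$
Consequently
$$\|y_{k+m}\|_\alpha^\alpha\le3(4m+1)^de^U\|y_{k+m}\|_\infty^\alpha\le\tfrac14\|y_{k+m}\|_\infty^{\alpha+\eta},$$
so $\tau\le k+m$. Sum over the multiples $k\le1/\Delta$ of $m$, and use (4.2) and (4.3):
$$1\ge\tfrac12\lfloor1/(m\Delta)\rfloor\,qe^{-U}.$$
This is the claimed bound. ∎

## 5. Increments of the free energy

Put $G_n=\log\|z_n\|_\theta$. The next estimate is what allows us to treat all lengths $n$, rather than most of them.

**Proposition 5.1.** $\displaystyle\lim_{k\to\infty}\limsup_{n\to\infty}\frac1k\,\mathbb E(G_{n+k}-G_n)_+=0$.

For $\ell>0$ and $u\in\mathbb R$, define
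$$J(\ell,u)=\max_{0\le\gamma\le\theta}\{\gamma u-\ell\Lambda(\gamma)\}.$$
By Proposition 4.2 the maximizer is unique. Call it $\gamma(u/\ell)$. Thus $J$ is convex and $C^1$, with $\partial_uJ=\gamma$ and $\partial_\ell J=-\Lambda(\gamma)$. We have $\gamma(a)=\theta$ for $a\ge b$.

Since $\Lambda'(\gamma+)\le\Lambda(2\gamma)/\gamma\le C\gamma^{2/3}$,
$$\gamma(a)\ge\min(\theta,ca^{3/2})\qquad(a>0). \tag{5.1}$$
Moreover, for $\alpha_0\in(0,\theta)$,
$$\gamma(a)\ge\alpha_0,\quad|a-a'|\le\delta\le\tfrac12\quad\Longrightarrow\quad|\gamma(a)-\gamma(a')|\le C_{\alpha_0}(\log1/\delta)^{-1/(2d+2)}. \tag{5.2}$$
Indeed, the slopes of $\Lambda$ between $\gamma(a)$ and $\gamma(a')$ differ by at most $\delta$. Apply Proposition 4.2 to the upper half of that interval, which lies in $[\alpha_0/2,\theta]$.

**Lemma 5.2.** *Let $\psi_\ell(u)=\mathbb E\min(1,e^{-\theta u}\|z_\ell\|_\infty^\theta)$. Uniformly in $u$,*
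$$e^{-J(\ell,u)-C\ell^{3/4}}\le\psi_\ell(u)\le e^{-J(\ell,u)}.$$

*Proof.* The upper bound follows from (2.1) and $\min(1,v^\theta)\le v^\gamma$ for $0\le\gamma\le\theta$.

For the lower bound, split time into $O(\sqrt\ell)$ blocks of length $O(\sqrt\ell)$, and restart from a maximizing site after each block. This gives $\log\|z_\ell\|_\infty\ge X=\sum X_i$, where the $X_i$ are independent. Let $K(\gamma)=\log\mathbb Ee^{\gamma X}$. By (2.1),
$$K(\gamma)\ge\ell\Lambda(\gamma)-C\ell^{3/4}.$$

Let $\mathbb E_\gamma$ denote the tilt by $e^{\gamma X-K(\gamma)}$, where $0\le\gamma\le\theta$. We have $\mathbb Ee^{2\theta|X_i|}\le e^{C\sqrt\ell}$, using (2.1) for the upper tail and a single path for the lower tail. Hence $\mathbb E_\gamma e^{\theta|X_i|}\le e^{C\sqrt\ell}$ and $\mathbb E_\gamma X_i^2\le C\ell$. The tilted variance of $X$ is therefore at most $C\ell^{3/2}$.

Let $\gamma$ maximize $\gamma u-K(\gamma)$ on $[0,\theta]$, and put $\phi(v)=\min(-\gamma v,(\theta-\gamma)v)$. This function is $\theta$-Lipschitz. By the optimality condition, it vanishes at $K'(\gamma)-u=\mathbb E_\gamma X-u$, including when $\gamma\in\{0,\theta\}$. Jensen's inequality gives
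$$\psi_\ell(u)\ge e^{K(\gamma)-\gamma u}\,\mathbb E_\gamma e^{\phi(X-u)}\ge e^{-J(\ell,u)-C\ell^{3/4}}.\qquad∎$$

**Lemma 5.3.** *Fix $n_0\ge0$. Put $h_x=\log z_{n_0}(x)$ on the support of $z_{n_0}$, and $\Sigma(\ell,y)=\sum_xe^{-J(\ell,y-h_x)}$. Then, uniformly in $n_0$,*
$$\mathbb P\big(|\log\Sigma(\ell,G_{n_0+\ell})|>C\ell^{3/4}\big)\le C/\ell .$$

*Proof.* We may take $\ell$ large. Condition on $\mathcal F_{n_0}$, and let
$$\zeta_x=e^{\theta h_x}\max_yZ_{n_0,n_0+\ell}(x,y)^\theta,\qquad\hat G=\theta^{-1}\log\sum_x\zeta_x .$$
The quantities $\sum\zeta_x$ and $\|z_{n_0+\ell}\|_\theta^\theta$ agree up to a factor $(2\ell+1)^d$. So $|\hat G-G_{n_0+\ell}|\le C\log\ell$.

The function $A(y)=\sum_x\min(1,\zeta_xe^{-\theta y})$ is nonincreasing, and $A(\hat G)=1$. Its mean $\bar A(y)=\sum_x\psi_\ell(y-h_x)$ is continuous. By (2.2), its variance is at most $(4\ell+1)^d\bar A(y)$.

Apply Markov's inequality at the smallest $y$ with $\bar A(y)\le1/\ell$. Apply Chebyshev's inequality at the largest $y$ with $\bar A(y)\ge\ell^{d+1}$, if there is one. We find that $1/\ell<\bar A(\hat G)<\ell^{d+1}$ with probability at least $1-C/\ell$. Now use Lemma 5.2 and the fact that $J$ is $\theta$-Lipschitz in $u$. ∎

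The next lemma says that fast growth persists to a longer time scale.

**Lemma 5.4.** *Fix $s_0>0$. Put $m'=\lceil m^{1.01}\rceil$, $N=\lceil m^{1.1}\rceil$ and $\eta_m=(\log m)^{-1/(2d+2)}$. There is $C_1$ such that, for all large $m$, all $s\in[s_0,2s_0]$ and all $n\ge N$,*
$$\mathbb P\big(G_{n+m}-G_n\ge sm,\ \ G_{n+m'}-G_n<(s-C_1\eta_m)m'\big)\le C/m .$$

*Proof.* Take $n_0=n-N$ in Lemma 5.3. Put $u_x=G_n-h_x$ and $\mathcal E=Cm^{0.825}$. Outside an event of probability $C/m$,
$$|\log\Sigma(N+r,G_{n+r})|\le\mathcal E\quad\text{for }r=0,m,m',\qquad\min_xu_x\ge-N^{3/4}. \tag{5.3}$$
The last bound follows from Lemma 2.2(ii), by restarting at a maximizer of $h$. Assume (5.3) and $G_{n+m}-G_n\ge sm$.

The function $\varphi_x(r)=J(N+r,u_x+sr)$ is convex, with derivative
$$\varphi_x'(r)=s\gamma_x(r)-\Lambda(\gamma_x(r)),\qquad\gamma_x(r)=\gamma\Big(\frac{u_x+sr}{N+r}\Big).$$
We know that $\sum_xe^{-\varphi_x(0)}\le e^{\mathcal E}$ and $\sum_xe^{-\varphi_x(m)}\ge e^{-\mathcal E}$. Hence the set $\mathcal B=\{x:\varphi_x(m)-\varphi_x(0)\le3\mathcal E\}$ satisfies
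$$\sum_{x\in\mathcal B}e^{-\varphi_x(m)}\ge\tfrac12e^{-\mathcal E}. \tag{5.4}$$

Choose $\alpha_0\in(0,\theta)$ such that $\Lambda(\gamma)\le s_0\gamma/2$ on $[0,\alpha_0]$. We claim that for each $x\in\mathcal B$ there is $r\in\{0,m/2\}$ with
$$\gamma_x(r)\ge\alpha_0,\qquad\varphi_x'(r)\le Cm^{-0.175}. \tag{5.5}$$
If $\varphi_x'(0)<0$, take $r=0$. Otherwise, convexity gives $\varphi_x'(m/2)\le6\mathcal E/m$. By (5.3) and (5.1), $\gamma_x(m/2)\ge cm^{-0.15}$. If $\gamma_x(m/2)<\alpha_0$, this would give $\varphi_x'(m/2)\ge c'm^{-0.15}$, which is impossible for large $m$. This proves (5.5).

Consider the ratios $(u_x+\sigma r)/(N+r)$ with $0\le r\le m'$ and $0\le\sigma\le s$. If $u_x\ge2bN$, then $\gamma=\theta$ at all of them. Otherwise they differ from each other by at most $Cm'/N\le Cm^{-0.09}$. In both cases, (5.2) and (5.5) show that, for $x\in\mathcal B$, we have $\gamma\ge\alpha_0/2$ at all these ratios and $\varphi_x'\le C\eta_m$ on $[0,m']$.

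Put $s'=s-C_1\eta_m$, with $C_1$ large. For $x\in\mathcal B$ we obtain
$$J(N+m',u_x+s'm')\le\varphi_x(m)+C\eta_mm'-\tfrac12\alpha_0C_1\eta_mm'\le\varphi_x(m)-\eta_mm'.$$
By (5.4), $\Sigma(N+m',G_n+s'm')\ge\frac12e^{\eta_mm'-\mathcal E}>e^{\mathcal E}$. Since $\Sigma$ is nonincreasing in its second argument, (5.3) forces $G_{n+m'}>G_n+s'm'$. ∎

*Proof of Proposition 5.1.* Fix $s_0>0$. Put $m_0=k$ and $m_{j+1}=\lceil m_j^{1.01}\rceil$. Both $\sum_j\eta_{m_j}$ and $\sum_j1/m_j$ tend to $0$ as $k\to\infty$.

For large $k$, apply Lemma 5.4 repeatedly, starting from $s=2s_0$, until the first $j$ with $m_j\ge n^{0.8}$. For large $n$, the condition $N\le n$ holds at each step, and $m_j\le n$. Thus
$$\mathbb P(G_{n+k}-G_n\ge2s_0k)\le C\sum_i\frac1{m_i}+\mathbb P(G_{n+m_j}-G_n\ge s_0n^{0.8}).$$
The last term tends to $0$ as $n\to\infty$, by Lemma 2.2(ii).

Finally, $\mathbb Ee^{\theta(G_{n+k}-G_n)}\le M_k(\theta)\le e^{Ck}$. So the variables $(G_{n+k}-G_n)_+/k$ are uniformly integrable. ∎

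## 6. There are few competitors

For a probability vector $\pi$ and $u\ge0$, put
$$\mathcal N(\pi,u)=\sum_x\min(1,u\pi(x)).$$
This bounds both the number of atoms larger than $1/u$, and $u$ times the total mass of the remaining atoms.

**Proposition 6.1.** *(a) The nonnegative variables $R_n=G_n-\log Z_n$ are tight.*

*(b) For every $\delta>0$,*
$$\lim_{u\to\infty}\limsup_n\max_{t\le n}\mathbb P\big(\mathcal N(\pi_{n,t},u)\ge u^\delta\big)=0.$$

*(c) We have*
$$\lim_{A\to\infty}\limsup_n\max_{1\le t\le n}\mathbb P\big(\rho_n(|\omega(t,S_t)|\le A)<e^{-2A}\big)=0 .$$

*Proof.* We begin with two observations.

First, fix $\delta\in(0,1)$. By Proposition 3.1, Lemma 2.3 applies with $\gamma=\delta\theta/4$ and provides some $s>0$. For large even $k$, put $g=\theta sk/2$ and $\xi_x=Z_{0,k}(x,x)$. Then $\mathbb P(\xi_x^\theta\ge e^{2g})\ge e^{-\delta g/2}$.

Suppose $\pi$ is deterministic and $\mathcal N(\pi,e^g)\ge e^{\delta g}$. Then $\sum_x\min(1,e^g\pi(x))1\{\xi_x^\theta\ge e^{2g}\}$ has mean at least $e^{\delta g/2}$. By (2.2), this sum is at least $1$ with probability $1-o(1)$ as $k\to\infty$, uniformly in $\pi$. On that event,
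$$\sum_x\pi(x)\xi_x^\theta\ge e^g\qquad\text{and}\qquad\sum_x\pi(x)\xi_x\ge e^g. \tag{6.1}$$

Second, for a nonzero, finitely supported array $c(x,y)\ge0$, put $\Phi(h)=\log\|\sum_xe^{h(x)}c(x,\cdot)\|_\theta$. This is a convex function of $h$, and its gradient is a probability vector. So if $h$ is independent of $c$ and has identically distributed coordinates,
$$\mathbb E(\Phi(h)-\Phi(0))_-\le\mathbb E\,h(0)_-. \tag{6.2}$$

(a) If $R_n\ge g/\theta$, every atom of $\pi=z_n^\theta/\|z_n\|_\theta^\theta$ is at most $e^{-g}$, so $\mathcal N(\pi,e^g)=e^g$. Apply (6.1) to the next $k$ layers. With conditional probability $1-o(1)$, we get $G_{n+k}-G_n\ge g/\theta=sk/2$. Proposition 5.1 now gives tightness.

(b) Insert $k$ independent layers of weights after time $t$. Let $\xi_x$ be the partition function from $x$ to $x$ across them. The new endpoint vector $z'$ has the law of $z_{n+k}$, and
$$z'\ge\sum_xz_t(x)\,\xi_x\,Z_{t,n}(x,\cdot).$$
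Put $G'=\log\|z'\|_\theta$. By (6.2) and Lemma 2.2(ii), $\mathbb E(G'-G_n)_-\le Ck^{2/3}$. Therefore
$$\mathbb E(G'-G_n)_+\le\mathbb E(G_{n+k}-G_n)+Ck^{2/3}. \tag{6.3}$$
On the event $\{\mathcal N(\pi_{n,t},e^g)\ge e^{\delta g},\ R_n\le g/2\}$, (6.1) gives
$$G'\ge\log\|z'\|_1\ge\log Z_n+g\ge G_n+g/2$$
with conditional probability $1-o(1)$. Since $g$ is proportional to $k$, the bound (6.3), Proposition 5.1 and part (a) prove (b) along $u=e^g$. These values form a geometric sequence. The general case follows because $\mathcal N$ is monotone in $u$ and $\delta$ is arbitrary.

(c) Fix a unit vector $\mathbf e$, and put $c(x,y)=z_{t-1}(x-\mathbf e)Z_{t,n}(x,y)$. This array is independent of layer $t$. The vector $z^*=\sum_xc(x,\cdot)$ is distributed as a translate of $z_{n-1}$, and
$$z_n\ge(2d)^{-1}\sum_xe^{\omega(t,x)}c(x,\cdot).$$
By (6.2), the negative part of $G_n-\log\|z^*\|_\theta$ has bounded mean. Its mean equals $\mathbb E(G_n-G_{n-1})\le\theta^{-1}\log M_1(\theta)$. So its positive part also has bounded mean. By (a), the ratios $Z_n/\|z^*\|_1$ are tight, uniformly in $n$ and $t$.

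With probability at least $1-2\mathbb P(|\omega|>A)$, sites with $|\omega(t,x)|\le A$ carry at least half the mass of $c$. In that case
$$\rho_n(|\omega(t,S_t)|\le A)\ge\frac{e^{-A}\|z^*\|_1}{4dZ_n}.$$
This proves (c). ∎

## 7. There is only one pure state

We use the following classical result.

**Deny's theorem** ([15]; see also [22]). *Let $\kappa$ be a finite, compactly supported positive measure on $\mathbb R$ that charges $\mathbb R\setminus\{0\}$. Every continuous solution $f\ge0$ of $f=f*\kappa$ is a sum of at most two terms $e^{-\alpha y}P_\alpha(y)$, where $\alpha\in\mathbb R$ and $P_\alpha\ge0$ has every point of $\operatorname{supp}\kappa$ as a period.*

Suppose $\nu$ is a nonzero positive Radon measure with $\nu=\nu*\kappa$. Convolve it with a continuous bump function and integrate over a period. This gives $\alpha\in\mathbb R$ and $c,h>0$ such that
$$\nu([y,y+h])\ge ce^{-\alpha y}\qquad\text{for all }y\in\mathbb R. \tag{7.1}$$
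In particular, $\nu$ cannot be finite.

Theorems 2 and 3 follow at once from the next proposition.

**Proposition 7.1.** *Let $0\le a_j\le b_j\le n_j$ be integers with $b_j-a_j\to\infty$, and let $y_j\in\mathbb R$. Along a subsequence, $\mathbb E\mathcal D_{n_j}(a_j,b_j)\to0$, and $\mathbb P(|\log Z_{n_j}-y_j|\le B)\to0$ for every $B$.*

*Proof.* We suppress $j$, and write $\rho=\rho_{n_j}$ and $\pi_t=\pi_{n_j,t}$. Sample the environment, and then a path $S$ from $\rho$. All auxiliary random variables below are independent of this pair. Denote the joint law by $\mathbf Q$ and its expectation by $\mathbf E$.

Under $\rho$ the path is a Markov chain. Write $\pi_t(\cdot\mid S_s)$ for the quenched conditional law of its position at time $t$, given its position at time $s$. Define
$$q_t=\pi_t(S_t),\qquad w_{s,t}=w_{t,s}=\frac{q_t}{\pi_t(S_t\mid S_s)}=\frac{q_s}{\pi_s(S_s\mid S_t)}.$$
Informally, when $|t-s|$ is large, $w_{s,t}$ is the weight of the pure state containing $S$. Since it is a likelihood ratio,
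$$\mathbf Ew_{s,t}\le1,\qquad\mathbf E(1-w_{s,t})_+=\mathbb E\mathcal D_n(s,t). \tag{7.2}$$
Proposition 6.1(b) shows that $\log q_t$ is tight, uniformly in $t$. Since $w_{s,t}\ge q_t$, the logarithms of $w_{s,t}$ and of $\pi_t(S_t\mid S_s)$ are uniformly tight too.

### Step 1. A window in which the weight is constant

Let $t_*$ be uniform in the middle third of $[a_j,b_j]$. Put
$$c_j^\pm(r)=\mathbf E\big\|\pi_{t_*}(\cdot\mid S_{t_*\pm r})\big\|_2^2 .$$
By the Markov property, these conditional laws form reverse martingales in $r$. Thus $c_j^\pm$ is nonincreasing, and its decrements are their mean square $\ell^2$ distances.

Pass to a subsequence along which $c_j^\pm(r)$ converges for each $r$. Choose $L=L_j\to\infty$ so slowly that
$$L^3=o(b_j-a_j),\qquad c_j^\pm(L)-c_j^\pm(L^3)\to0 .$$
Put $T=L^2$ and $W=w_{t_*-3T,\,t_*+3T}$. We write $\approx$ when a difference tends to $0$ in probability, using the $\ell^1$ norm for vectors.

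We claim that, uniformly in the offsets of $s,t$ from $t_*$,
$$w_{s,t}\approx W\qquad\text{if }s,t\in t_*+[-3T,3T],\quad|s-t|\ge L. \tag{7.3}$$
Indeed, shifting $t_*$ by at most $3T$ changes its law by $o(1)$ in total variation. For $s<t$, the choice of $L$ therefore gives $\pi_t(S_t\mid S_s)\approx\pi_t(S_t\mid S_{t_*-3T})$. By tightness, $w_{s,t}\approx w_{t_*-3T,t}$. Now move the right endpoint in the same way, using $c_j^+$.

If in addition $t\in t_*+[1,T]$, then
$$\pi_t(\cdot\mid S_s)\approx\pi_t(\cdot\mid S_{t-L}). \tag{7.4}$$
To see this, condition on the environment, the times, and the path outside $(t-L,t+L)$. Then $S_t$ has law $\beta=\pi_t(\cdot\mid S_{t-L},S_{t+L})$, and $\pi_t(\cdot\mid S_s)$ is determined. The expected total variation distance between these two laws is
$$\mathbf E\Big(1-\frac{\pi_t(S_t\mid S_s)}{\beta(S_t)}\Big)_+=\mathbf E\Big(1-\frac{w_{t-L,t}\,w_{t,t+L}}{w_{s,t}\,w_{t-L,t+L}}\Big)_+ .$$
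This tends to $0$ by (7.3). The same holds with $t-L$ in place of $s$, which proves (7.4).

### Step 2. An exchangeable limit

Let $t_1,t_2,\dots$ be conditionally independent and uniform in $t_*+[1,T]$. For $i\ge2$, we have $|t_i-t_1|\ge L$ with probability tending to $1$. Put
$$\mu_i=\pi_{t_i}(\cdot\mid S_{t_i-L}),\qquad v_i=\mu_i(S_{t_i}),\qquad\omega_i=\omega(t_i,S_{t_i}),\qquad H=\log Z_{n_j}-y_j,$$
and
$$f_i(u)=\sum_x\min\big(1,\ u\,(\pi_{t_i}(x)-W\mu_i(x))_+\big),\qquad u\ge0 .$$
The function $f_i$ counts competitors outside the state of $S$. It is nondecreasing, concave and 1-Lipschitz, with $f_i(0)=0$. Such functions form a compact set for locally uniform convergence. Also
$$f_i(u)\le\mathcal N(\pi_{t_i},u)\le f_i(u)+uW. \tag{7.5}$$

Along a further subsequence, $(W,H,(v_i,\omega_i,f_i)_{i\ge1})$ converges in law, where $H$ and the $\omega_i$ may take the values $\pm\infty$. We keep the same notation for the limit. In the limit, $W>0$, $\mathbf EW\le1$ and $v_i\in(0,1]$. The triples $(v_i,\omega_i,f_i)$ are exchangeable jointly with $(W,H)$.

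The limit satisfies, for all $\delta>0$,
$$\lim_{u\to\infty}\mathbf Q(f_1(u)>u^\delta)=0, \tag{7.6}$$
and, for all $u,B>0$,
$$\mathbf Q\big(W<1/u,\ f_1(u)<B\big)\le2(B+1)/u. \tag{7.7}$$
The first statement follows from (7.5) and Proposition 6.1(b).

For the second, work before the limit. The event in (7.7) implies $\mathcal N(\pi_{t_1},u)\le B+1$. When this holds, atoms of size at most $2/u$ have total mass at most $2(B+1)/u$. Moreover $q_{t_1}\le w_{t_1-L,t_1}\le2W$ with probability tending to $1$. The event in (7.7) is open, so the bound passes to the limit.

### Step 3. Changing one weight on the path

Return to finite $j$, and let $\tilde\omega$ be an independent copy of a single weight. By (H2), its law is not a point mass. Take $A$ so large that its restriction to $(-A,A)$ is nonzero and not a point mass. Choose $A$ so that $\pm A$ are not atoms of $\tilde\omega$ or of the limiting $\omega_1$.

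If both $\omega_1$ and $\tilde\omega$ lie in $(-A,A)$, exchange them and put $\varepsilon=e^{\tilde\omega-\omega_1}-1$. Otherwise do nothing and put $\varepsilon=0$. The path and the times stay fixed. Primes denote quantities computed after this operation.

The partition function is multiplied by $D=1+\varepsilon q_{t_1}$. So the quenched probability of $S$ is multiplied by $(1+\varepsilon)/D$, which lies in $[e^{-2A},e^{2A}]$. For each fixed path, the exchange is an involution that preserves the product law of the weights. Summing over paths gives, for every bounded function $F$ of the configuration,
$$\mathbf EF=\mathbf E\Big[\frac{1+\varepsilon}D\,F'\Big]. \tag{7.8}$$
In particular, (7.3) and (7.4) also hold for the primed configuration.

We have the exact formulas
$$q'_{t_1}=\frac{(1+\varepsilon)q_{t_1}}D,\qquad v_1'=\frac{(1+\varepsilon)v_1}{1+\varepsilon v_1}.$$
Since $W\approx q_{t_1}/v_1$ and $W'\approx q'_{t_1}/v_1'$, it follows that
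$$DW'\approx W(1+\varepsilon v_1)\approx W+\varepsilon q_{t_1}.$$

Now let $i\ge2$. The law $\pi_{t_i}(\cdot\mid S_{t_1})$ is unchanged by the operation, because it conditions on visiting the modified site. By (7.4),
$$\mu_i'\approx\pi_{t_i}(\cdot\mid S_{t_1})\approx\mu_i .$$
Also $D\pi'_{t_i}=\pi_{t_i}+\varepsilon q_{t_1}\pi_{t_i}(\cdot\mid S_{t_1})$. Therefore
$$D(\pi'_{t_i}-W'\mu_i')\approx\pi_{t_i}-W\mu_i .$$

We can now pass to the limit in (7.8), for bounded continuous functions of finitely many coordinates. In the limit, (7.8) holds for functions of $(W,H,(v_i,\omega_i,f_i)_{i\ge2})$, with $D=1+\varepsilon Wv_1$ and
$$W'=\frac{W(1+\varepsilon v_1)}D,\qquad H'=H+\log D,\qquad(v_i',\omega_i',f_i')=\big(v_i,\omega_i,f_i(\cdot/D)\big). \tag{7.9}$$
This is an identity between measures, so it extends to all nonnegative measurable functions. Note that $1-W'=(1-W)/D$.

### Step 4. In the limit, $\mathbf Q(W<1,\ |\omega_1|<\infty)=0$

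Suppose that $\mathbf Q(W<1,|\omega_1|<A)>0$, with $A$ as in Step 3. The event $\{W<1\}$ is preserved by (7.9). Let $\mathbf Q_0,\mathbf E_0$ denote conditioning on it, and put
$$Y=\log\frac W{1-W},\qquad\tilde f_i(u)=f_i\Big(\frac u{1-W}\Big).$$
Then $Y'=Y+\log(1+\varepsilon v_1)$, while $\tilde f_i'=\tilde f_i$ for $i\ge2$.

By de Finetti's theorem, the empirical measures of $(v_i,\omega_i,\tilde f_i)_{i\ge2}$ converge to a random probability measure $\chi$. Conditionally on $(Y,\chi)$, the triple $(v_1,\omega_1,\tilde f_1)$ has law $\chi$. Moreover $\chi'=\chi$.

Define a positive measure $\kappa_\chi$ by
$$\int\phi\,d\kappa_\chi=\mathbf E_0\Big[\frac{1+\varepsilon}{1+\varepsilon v_1}\,\phi\big(\log(1+\varepsilon v_1)\big)\ \Big|\ \chi\Big].$$
It is finite and supported in $[-2A,2A]$. It charges $\mathbb R\setminus\{0\}$ whenever $\chi(|\omega|<A)>0$, and by assumption this event has positive probability.

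Apply (7.8) to functions $1\{W<1\}\,\phi(Y)\,\psi(\chi)/W$. Since $1/W=1+e^{-Y}$ and $DW'=W(1+\varepsilon v_1)$, we find that the measure
$$\nu_\chi(dy)=(1+e^{-y})\,\mathbf Q_0(Y\in dy\mid\chi)$$
satisfies $\nu_\chi=\nu_\chi*\kappa_\chi$ almost surely.

Hence (7.1) holds for $\nu_\chi$ with positive probability. The exponent $\alpha$ there is positive, because $\nu_\chi([0,\infty))\le2$. So there are a deterministic $\delta>0$ and a set of values of $\chi$ of positive probability on which
$$\mathbf Q_0(Y\le-g\mid\chi)\ge\delta e^{-(1-3\delta)g}\qquad\text{for all }g\ge0 .$$

By monotonicity and concavity, $f_1\le\tilde f_1\le f_1/(1-W)$. So (7.6) shows that $\mathbf Q_0(\tilde f_1(e^g)<e^{2\delta g}\mid\chi)\to1$ in probability as $g\to\infty$. Since $Y$ and $\tilde f_1$ are conditionally independent given $\chi$, for large $g$ we get
$$\mathbf Q\big(W<e^{-g},\ f_1(e^g)<e^{2\delta g}\big)\ge ce^{-(1-3\delta)g}.$$
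By (7.7), the left side is at most $4e^{-(1-2\delta)g}$. This is a contradiction.

### Step 5. In the limit, $W=1$

Work before the limit. Fix $\eta>0$ and $A>0$, and let
$$E_1=\{|\omega_1|\le A\},\qquad E_2=\{w_{t_1+L,\,t_1+2L}\le1-\eta\}.$$
Given the environment and the times, $E_1$ depends only on $S_{t_1}$, and $E_2$ depends only on the path from time $t_1+L$ onwards. The Markov property gives
$$\mathbf E[\rho(E_1)\rho(E_2)]\le\mathbf Q(E_1\cap E_2)+\mathbf E\big[1_{E_1}(1-w_{t_1,t_1+L})_+\big].$$
Here the last term is the expectation, on $E_1$, of the total variation distance between $\pi_{t_1+L}(\cdot\mid S_{t_1})$ and $\pi_{t_1+L}$.

Both terms on the right tend to $0$, by Step 4 and (7.3). Thus
$$\limsup\mathbf Q(E_2)\le\limsup\mathbf Q\big(\rho(E_1)<e^{-2A}\big).$$
Letting $A\to\infty$ and using Proposition 6.1(c), we get $\mathbf Q(E_2)\to0$. So $W\ge1$ in the limit. Since $\mathbf EW\le1$, we conclude that $W=1$.

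By (7.2), $\mathbf E\,\mathcal D_{n_j}(t_*-3T,t_*+3T)\to0$. For a Markov chain, $\mathcal D_n(s,t)$ cannot increase when the interval $[s,t]$ is enlarged. Hence $\mathbb E\mathcal D_{n_j}(a_j,b_j)\to0$.

### Step 6. The free energy does not concentrate

In the limit we now have $D=1+\varepsilon v_1$ and $H'=H+\log(1+\varepsilon v_1)$. Let $\chi$ be the limiting empirical measure of $(v_i,\omega_i)_{i\ge2}$. Define $\kappa_\chi$ as in Step 4, with $\mathbf E$ in place of $\mathbf E_0$. Let $\nu_\chi$ be the restriction to $\mathbb R$ of the conditional law of $H$ given $\chi$.

As before, de Finetti's theorem and (7.8) give $\nu_\chi=\nu_\chi*\kappa_\chi$. But $\nu_\chi$ is finite. By (7.1), it vanishes whenever $\chi(|\omega|<A)>0$. Since $A$ can be arbitrarily large,
$$\mathbf Q(|H|<\infty,\ |\omega_1|<\infty)=0 .$$

Before the limit, this says that $\mathbf E[1\{|H|\le B\}\,\rho(E_1)]\to0$ for all $A$ and $B$. Proposition 6.1(c) then gives $\mathbb P(|H|\le B)\to0$. ∎

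## 8. Proofs of Theorem 1 and Corollary 4

Put
$$\epsilon(K)=\sup_n\max_{t\le n}\mathbb E\,\rho_n^{\otimes2}(|S_t-S_t'|>K).$$
A path moves at most distance $r$ in $r$ steps. So for $t\ge r$,
$$\rho_n^{\otimes2}(|S_t-S_t'|>2r)\le\rho_n^{\otimes2}(|S_{t-r}-S_t'|>r)\le\mathcal D_n(t-r,t).$$
For $t<r$ the left side is zero. By Theorem 2, $\epsilon(K)\to0$ as $K\to\infty$.

*Proof of Theorem 1.* Let $a=\pi_{n,t}(\ell_{n,t})$ be the largest atom. For any $K_0$ and $K$,
$$\rho_n^{\otimes2}(|S_t-S_t'|\le K_0)\le(2K_0+1)^da,\qquad a\,\rho_n(|S_t-\ell_{n,t}|>K)\le\rho_n^{\otimes2}(|S_t-S_t'|>K).$$
By the first inequality, $a\ge\frac12(2K_0+1)^{-d}$ outside an event of probability at most $2\epsilon(K_0)$. Hence
$$\mathbb E\,\rho_n(|S_t-\ell_{n,t}|>K)\le2\epsilon(K_0)+2(2K_0+1)^d\epsilon(K).$$
Let $K\to\infty$, and then $K_0\to\infty$. ∎

*Proof of Corollary 4.* (a) Choose $K_i\uparrow\infty$ with $\epsilon(K_i)\le2^{-i}$, and put $\phi(r)=\#\{i\ge1:K_i<r\}$. Let $\Gamma^n$ be a nearest-neighbour path from $0$ that minimizes the $\rho_n$-mean of $\frac1n\sum_t\phi(|S_t-\Gamma_t^n|)$. By comparison with an independent sample $S'$, the minimum has expectation at most $\sum_i\epsilon(K_i)\le1$. Since $\phi(r)\uparrow\infty$, Markov's inequality gives the claim.

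(b) The quenched covariance of $1\{S_s=S_s'\}$ and $1\{S_t=S_t'\}$ is at most $2\mathcal D_n(s,t)$. So Theorem 2 gives the statement about the variance. By Cauchy–Schwarz,
$$\rho_n^{\otimes2}(S_t=S_t')\ge(2K+1)^{-d}\rho_n^{\otimes2}(|S_t-S_t'|\le K).$$
The quenched mean of $O_n$ is therefore at least $\frac12(2K+1)^{-d}$, outside an event of probability at most $2\epsilon(K)$. Chebyshev's inequality completes the proof. ∎
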